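# Deflated Spectral Estimators and Phase Retrieval with Arbitrary Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A system of degree-$d$ polynomial measurements of an $N$-dimensional signal can always be linearized, at the price of order $N^d$ unknowns. For phase retrieval with a general measurement matrix, known polynomial-time methods improve on the resulting $N^2$ by at most a constant factor. We show that, when the signal is random or slightly perturbed, linearization can be beaten by a polynomial factor for *every* polynomial measurement system. We introduce deflated spectral estimators (DSEs), which repeat a linear spectral step after discarding the part of the data that is already explained. At every polynomial signal-to-noise ratio, and with no assumption on the system, a DSE denoises the measurements with squared error $O(\sigma^2N^{d-c})$. The constant $c>0$ depends only on $d$ and on the exponent of the signal-to-noise ratio. As a consequence, any phase retrieval matrix with $N^{2-c}$ rows, after an inverse-polynomial random perturbation, admits stable recovery of such signals to arbitrary precision in polynomial time. The same holds for systems of $N^{d-c}$ forms of degree $d$.

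## 1. Introduction

Consider a signal $\mathbf x\in\mathbb R^N$ that is observed through

$$\mathbf y=F(\mathbf x)+\sigma\mathbf e,\tag{1}$$

where $F:\mathbb R^N\to\mathbb R^M$ is a known polynomial map of degree at most $d$ and $\mathbf e$ is standard Gaussian noise. Phase retrieval is the case $F(\mathbf x)=|\mathbf A\mathbf x|^2$, with $d=2$ and $\mathbb R^N$ identified with $\mathbb C^{N/2}$. Following Ghods et al. (2018), we take the measurement system to be deterministic and the signal to be random. We ask what can be done in polynomial time when nothing is assumed about the system.

### 1.1 Phase Retrieval

Efficient recovery from few measurements is well understood when $\mathbf A$ is random or specially designed. Examples are Gaussian matrices (Candès et al., 2013; Candès & Li, 2014), coded diffraction patterns (Huang & Li, 2026), and polarization frames (Alexeev et al., 2014). For real Gaussian matrices and exponentially small noise, lattice reduction needs only $N+1$ measurements (Andoni et al., 2017; Song et al., 2021). Each of these results depends on its particular ensemble.

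For signals that may depend on $\mathbf A$, there is evidence of a quadratic barrier. Finding a vector whose measurement magnitudes are all close to one is conjectured to be hard for $N\ll M\ll N^2$ (Davis et al., 2021; see also Ghosh et al., 2020). Whether randomness of the signal alone can overcome this barrier is thus a natural question.

### 1.2 Spectral Estimators and Linearization

Spectral methods extract the leading eigenvector of a weighted sum of the measurement matrices (Netrapalli et al., 2013). Sharp results exist for Gaussian and orthogonally invariant designs (Mondelli & Montanari, 2019; Zhang et al., 2026). The linear spectral estimator (LSPE) of Ghods et al. (2018) applies to every $\mathbf A$. Its error bound, however, is four times the error of the best affine estimate of $\mathbf x\mathbf x^H$. For a Gaussian signal this remains of order $N^2$ unless $M$ is of order $N^2$.

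The method that applies to every system is linearization, which treats the monomials of $\mathbf x$ as independent unknowns (Balan et al., 2009). In general it needs order $N^d$ measurements and leaves a squared error of order $\sigma^2N^d$ in $F(\mathbf x)$. Algebraic refinements save a constant factor on generic quadratic systems (Kipnis & Shamir, 1999; Johnston et al., 2023; Dastidar et al., 2025), and Bhaskara et al. (2024) develop smoothed analyses of such methods.

Semidefinite programs can distinguish the output of any quadratic map from random data with far fewer measurements (Barak et al., 2018). Their guarantees for inverting the map need further hypotheses, and Barak et al. (2019) leave the general high-precision case as a conjecture.

### 1.3 Contributions

We propose *deflated spectral estimators* (DSEs). We prove the following for signals that are Gaussian, or are arbitrary vectors with a small Gaussian perturbation in the sense of Spielman & Teng (2004).

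- **Every system can be denoised below the linearization bound.** For any polynomial map and any polynomial signal-to-noise ratio, a DSE has squared error $O(\sigma^2N^{d-c})$ (Theorem 2). No incoherence, conditioning, expansion or randomness of $F$ is required.
- **Low-rank injectivity implies efficient recovery.** Suppose the lifted measurement operator is injective on matrices of rank $N^{1-c}$, with *any* inverse-polynomial constant. Then the signal is recovered stably and to arbitrary precision (Theorem 3).
- **Smoothed systems need polynomially fewer equations.** Perturbed phase retrieval matrices with $N^{2-c}$ rows, and perturbed systems of $N^{d-c}$ forms, are solvable in polynomial time (Corollary 2).

To our knowledge, these are the first polynomial savings over linearization for arbitrary or smoothed systems at inverse-polynomial noise levels. The savings are modest: $c$ is small and decreases as the signal-to-noise exponent grows. We do not reach the near-linear number of measurements that parameter counting suggests.

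Several ingredients have precedents. The spectral matrix is modeled on the LSPE and on tensor unfolding (Richard & Montanari, 2014). The weights resemble Lewis weights (Cohen & Peng, 2015). Adding noise to control adaptivity comes from Dwork et al. (2015). The integration by parts is that of Stein (1981), in its classical second-order form (Bakry et al., 2014). The new step is to apply it to the posterior of the signal, which shows that a spectral method still works on a system chosen from the data.

### 1.4 Notation

The norm $\|\cdot\|$ is Euclidean for vectors and Frobenius for matrices and tensors. The operator norm is $\|\cdot\|_{\rm op}$, and $\|\mathbf v\|_{\mathbf W}^2=\mathbf v^T\mathbf W\mathbf v$. The degree $d\ge2$ and an exponent $\alpha>0$ are fixed. Constants hidden in $O(\cdot)$ and $\lesssim$ depend only on them, and $N$ is assumed to exceed such a constant. "Polynomial time" means a number of real arithmetic operations, singular value decompositions and Gaussian draws that is polynomial in $M$ and $N^d$.

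## 2. Deflated Spectral Estimators

We first construct the weights, then state the estimator, and finally bound its error. Section 3 applies the results to phase retrieval.

### 2.1 Deflation and Weights

Write $F(\mathbf x)=L(\mathbf x^{\otimes d})+F_{\rm low}(\mathbf x)$. Here $F_{\rm low}$ has degree less than $d$, and $L$ is linear and invariant under permutations of the tensor factors. Put $B(\mathbf v_1,\dots,\mathbf v_d)=L(\mathbf v_1\otimes\dots\otimes\mathbf v_d)$. For a subspace $\mathcal E\subseteq\mathbb R^N$, let

$$\mathcal N(\mathcal E)=\operatorname{span}\{B(\mathbf p,\mathbf v_2,\dots,\mathbf v_d):\mathbf p\in\mathcal E,\ \mathbf v_j\in\mathbb R^N\},\qquad\dim\mathcal N(\mathcal E)\le N^{d-1}\dim\mathcal E.$$

If $\mathbf x=\mathbf p+\mathbf h$ with $\mathbf p\in\mathcal E$, then $L(\mathbf x^{\otimes d})$ equals $L(\mathbf h^{\otimes d})$ modulo $\mathcal N(\mathcal E)$. Discarding $\mathcal N(\mathcal E)$ therefore leaves a system of the same kind for the error $\mathbf h$. We call this *deflation*.

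For positive semidefinite matrices $\mathbf C',\mathbf C\in\mathbb R^{N\times N}$ and $\mathbf W\in\mathbb R^{M\times M}$, define

$$\mathbf T(\mathbf C',\mathbf C)=L\,\big(\mathbf C'\otimes\mathbf C^{\otimes(d-1)}\big)\,L^T.$$

Define the positive semidefinite $N\times N$ matrix $\boldsymbol\Phi(\mathbf W,\mathbf C)$ by the identity $\operatorname{tr}(\mathbf C'\boldsymbol\Phi(\mathbf W,\mathbf C))=\operatorname{tr}(\mathbf W\mathbf T(\mathbf C',\mathbf C))$ for all $\mathbf C'$. It records how strongly the weighted system sees each direction of the signal. The following lemma is proved in Appendix A.

**Lemma 1 (Weights).** *Let $0\preceq\mathbf W^-\preceq w\mathbf I$, $0\prec\mathbf C\preceq\mathbf I$, $\beta>0$, and a subspace $\mathcal E$ be given. One can compute $\mathbf W$ and $\mathbf C'$ such that*

- *(a) $0\preceq\mathbf W\preceq\mathbf W^-$, and $\mathbf W$ vanishes on $\mathcal N(\mathcal E)$;*
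- *(b) $(\mathbf C')^{-1}=\mathbf C^{-1}+\beta\boldsymbol\Phi(\mathbf W,\mathbf C)$;*
- *(c) $\mathbf W^{1/2}\mathbf T(\mathbf C',\mathbf C)\mathbf W^{1/2}\preceq\mathbf I$;*
- *(d) $\operatorname{tr}(\mathbf W^--\mathbf W)\le w\,(\dim\mathcal N(\mathcal E)+2N/\beta)$.*

*If $\|L\|_{\rm op}\le1$, the computation takes at most $1+N\log_2(1+\beta wN^{d-1})$ iterations, each in polynomial time.*

### 2.2 The Estimator

Fix the parameters

$$R=\lceil4\alpha\rceil+2,\qquad\nu=3\sum_{j=0}^R(d-1)^j,\qquad c=\frac1{d\nu+3}.\tag{2}$$

For $d=2$, this gives $c=1/(6\lceil4\alpha\rceil+21)$.

**Assumptions 1.** *The map $F$ is arbitrary, scaled so that $\|L\|_{\rm op}\le1$. The noise level is known and satisfies $\sigma\ge N^{-\alpha}$. The signal is $\mathbf x=\mathbf x_0+\mathbf g$, where $\mathbf g\sim\mathcal N(\mathbf 0,\mathbf I_N)$ is independent of $\mathbf e$. The vector $\mathbf x_0$ is deterministic and unknown, may depend on $F$, and satisfies $\|\mathbf x_0\|\le N^{1/2+c}$.*

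The choice $\mathbf x_0=\mathbf 0$ gives the Gaussian prior of Ghods et al. (2018). At the other extreme, the perturbation has relative size about $N^{-c}$. Set

$$K=N^c,\quad k=\lfloor N/K\rfloor,\quad\beta=KN^{1-d},\quad\gamma=\sqrt N,\quad\bar\sigma=\sigma\sqrt{R+1},\quad w_t=\frac{N\gamma^{t-R}}{4\bar\sigma^2},$$

$$\Lambda_0=K^3,\qquad\Lambda_t=K^3\Lambda_{t-1}^{d-1},\qquad\zeta_t=(\Lambda_{t-1}N)^{(d-1)/2}.$$

Then $\Lambda_R=K^\nu$, and (2) implies

$$w_0\le1,\qquad\gamma\Lambda_R\le k,\qquad\Lambda_R^d\le N/K.\tag{3}$$

The estimator needs $R+1$ copies $\mathbf y^{(t)}=F(\mathbf x)+\bar\sigma\mathbf e^{(t)}$ with independent standard Gaussian noises. To obtain them, take an orthogonal matrix $\mathbf O$ of order $R+1$ whose first column has all entries $(R+1)^{-1/2}$. Draw fresh standard Gaussian vectors $\mathbf n_2,\dots,\mathbf n_{R+1}$, and set $\mathbf y^{(t)}=\mathbf y+\bar\sigma\sum_{j\ge2}O_{tj}\mathbf n_j$.

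**Estimator 1 (DSE).** *Start with $\mathcal E_0=\{\mathbf 0\}$, $\mathbf C_0=\mathbf I$ and $\mathbf W_0=w_0\boldsymbol\Pi_0$. Here $\boldsymbol\Pi_0$ projects onto the orthogonal complement of the coefficient vectors of $F_{\rm low}$. For $t=1,\dots,R$, carry out three steps.*

1. *Deflation. Apply Lemma 1 with $\mathbf W^-=\gamma\mathbf W_{t-1}$, $w=w_t$, $\mathbf C=\mathbf C_{t-1}$ and $\mathcal E=\mathcal E_{t-1}$. Call the result $(\mathbf W_t,\mathbf C_t)$. For $\boldsymbol\lambda\in\mathbb R^M$, let $\mathbf D_t(\boldsymbol\lambda)$ be the tensor*
$$\big(\mathbf C_t^{1/2}\otimes(\mathbf C_{t-1}^{1/2})^{\otimes(d-1)}\big)L^T\mathbf W_t\boldsymbol\lambda,$$
*unfolded as an $N\times N^{d-1}$ matrix.*
2. *Noisy sketch. Draw $\boldsymbol\Omega_t\in\mathbb R^{N^{d-1}\times9N}$ with independent $\mathcal N(0,1/(9N))$ entries. Replace it by $\mathbf 0$ if $\|\boldsymbol\Omega_t\|_{\rm op}>2N^{(d-2)/2}$. Add fresh Gaussian noise to $\zeta_t^{-1}\mathbf D_t(\mathbf y^{(t)})\boldsymbol\Omega_t$ so as to obtain*
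$$\mathbf Z_t=\zeta_t^{-1}\mathbf D_t(F(\mathbf x))\boldsymbol\Omega_t+\boldsymbol\Xi_t,\tag{4}$$
*where $\boldsymbol\Xi_t$ has independent standard Gaussian entries.*
3. *Spectral step. Let $\mathcal U_t$ be the span of the $k$ leading left singular vectors of $\mathbf Z_t$. Set $\mathcal E_t=\mathcal E_{t-1}+\mathbf C_t^{1/2}\mathcal U_t$.*

*Let $\mathcal P$ be the span of the eigenvectors of $\mathbf W_R$ with eigenvalue below $w_R/2$. The estimate $\hat{\mathbf y}$ is the orthogonal projection of $\mathbf y^{(R+1)}$ onto $\mathcal P+\mathcal N(\mathcal E_R)$.*

Step 2 can always be carried out. Lemma 1(c) gives

$$\|\mathbf D_t(\boldsymbol\lambda)\|\le\|\boldsymbol\lambda\|_{\mathbf W_t}.\tag{5}$$

Hence the map $\boldsymbol\lambda\mapsto\zeta_t^{-1}\mathbf D_t(\boldsymbol\lambda)\boldsymbol\Omega_t$ has norm at most $2\sqrt{w_R/N}=1/\bar\sigma$. The noise inherited from $\mathbf y^{(t)}$ thus has a known covariance that is at most the identity, and we add the difference.

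For $F(\mathbf x)_m=\mathbf x^T\mathbf Q_m\mathbf x$ with symmetric $\mathbf Q_m$, we have

$$\mathbf D_t(\mathbf y)=\mathbf C_t^{1/2}\Big(\sum_m[\mathbf W_t\mathbf y]_m\mathbf Q_m\Big)\mathbf C_{t-1}^{1/2}.$$

As in the LSPE, each coefficient in this sum is a linear function of all the measurements. Unlike the LSPE, the DSE keeps a subspace instead of one eigenvector. This matters because a general system need not determine the signal.

### 2.3 Estimation Error Analysis of DSEs

Write $|\mathbf v|_t=\|\mathbf v\|_{\mathbf C_t^{-1}}$, and let $\operatorname{dist}_t$ be the corresponding distance. Our central result says that the signal stays close to $\mathcal E_t$ in these increasingly strong norms. It is proved in Appendix B.

**Theorem 1 (Localization).** *Let Assumptions 1 hold. Estimator 1 runs in polynomial time, and always $\dim\mathcal E_R\le RN^{1-c}$ and $\dim\mathcal P\lesssim N^{d-c}$. With probability $1-O(N^{-c/d})$,*

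$$\operatorname{dist}_t(\mathbf x,\mathcal E_t)^2\le\Lambda_tN\qquad\text{for }t=0,\dots,R.\tag{6}$$

The error bound follows in Appendix C.

**Theorem 2 (Error of the DSE).** *Let Assumptions 1 hold. With probability $1-O(N^{-c/d})$,*

$$\|\hat{\mathbf y}-F(\mathbf x)\|^2\lesssim\sigma^2N^{d-c}.$$

**Remark 1.** After the first round, the deflated system depends on $\mathbf x$ and the error $\mathbf h$ is not Gaussian. The error could therefore be one of the exceptional points at which spectral methods fail. The noise in (4) prevents this, because it keeps the posterior of $\mathbf x$ smooth.

To see how smoothness helps, take $d=2$ and $\mathbf C_{t-1}=\mathbf I$, and let $\boldsymbol\psi$ be the gradient of the negative log-posterior. Integration by parts gives

$$\mathbf D_t(F(\mathbf x))\,\boldsymbol\psi\approx2\,\mathbf C_t^{1/2}\boldsymbol\Phi(\mathbf W_t,\mathbf I)\,\mathbf x.$$

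Since $\boldsymbol\psi$ is not too long, the right side lies near the leading singular space of the spectral matrix. The algorithm never computes $\boldsymbol\psi$, and no spectral gap is needed.

## 3. DSEs for Phase Retrieval Problems

We first treat arbitrary matrices, and then give conditions under which the signal itself is recovered.

### 3.1 Arbitrary Measurement Matrices

Identify $\mathbb R^N$ with $\mathbb C^{N/2}$ through $\mathbf J=[\mathbf I,\ \mathrm i\mathbf I]$. For $F(\mathbf x)=|\mathbf A\mathbf x|^2$ and symmetric $\mathbf X$, we have $L(\mathbf X)=\operatorname{diag}(\mathbf A\mathbf J\mathbf X\mathbf J^H\mathbf A^H)$. Thus $\|L\|_{\rm op}\le2\|\mathbf A\|_{\rm op}^2$, and Theorem 2 applies.

**Corollary 1 (Denoising of intensities).** *Let $\mathbf A\in\mathbb C^{M\times N/2}$ be any matrix with $\|\mathbf A\|_{\rm op}^2\le1/2$. Let $\mathbf x$ and $\sigma$ satisfy Assumptions 1, and let $\mathbf y=|\mathbf A\mathbf x|^2+\sigma\mathbf e$. With probability $1-O(N^{-c/2})$,*

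$$\big\|\hat{\mathbf y}-|\mathbf A\mathbf x|^2\big\|^2\lesssim\sigma^2N^{2-c}.$$

In particular, the error per measurement is $o(\sigma^2)$ once $M\gg N^{2-c}$.

### 3.2 Recovery of the Signal

We treat two cases together.

- In the *complex case*, $d=2$ and $\phi(\mathbf x)=\mathbf x\mathbf x^H$ for $\mathbf x\in\mathbb C^{N/2}$.
- In the *real case*, $d\ge2$ and $\phi(\mathbf x)=\mathbf x^{\otimes d}$ for $\mathbf x\in\mathbb R^N$.

For a subspace $\mathcal U$ over the corresponding field, let $\mathcal L(\mathcal U)$ be the real span of $\phi(\mathcal U)$. Call a real-linear map $\mathcal A$ *$(r,\eta)$-injective* if

$$\|\mathcal A(\mathbf X)\|\ge\eta\|\mathbf X\|\qquad\text{whenever }\mathbf X\in\mathcal L(\mathcal U)\text{ and }\dim\mathcal U\le r.$$

For $d=2$, this is a lower bound on symmetric or Hermitian matrices of rank at most $r$.

Set $\tau=N^{-(4\alpha+2d+2)}$ and $\alpha'=\alpha+d(2\alpha+d+1)$. Let $c'=c/(3d)$, where $c$ is given by (2) with $\alpha'$ in place of $\alpha$.

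**Assumptions 2.** *The data are $\mathbf y=\mathcal A(\phi(\mathbf x))+\mathbf n$. The map $\mathcal A$ satisfies $\|\mathcal A\|_{\rm op}\le1$ and is $(N^{1-c'},N^{-\alpha})$-injective. The signal is $\mathbf x=\mathbf x_0+\mathbf g$, with $\mathbf g$ standard Gaussian in $\mathbb R^N$ and $\mathbf x_0$ deterministic, $\|\mathbf x_0\|\le N^{1/2+c'}$. The noise $\mathbf n$ may depend arbitrarily on $\mathbf x$ and satisfies $\|\mathbf n\|\le N^{-\alpha'-1}$.*

**Estimator 2 (DSE with refinement).**

1. *Run Estimator 1 with exponent $\alpha'$, $F=\frac12\mathcal A\circ\phi$ and $\sigma=N^{-\alpha'}$. Its input is $\frac12\mathbf y+\sigma\mathbf e$, where $\mathbf e$ is fresh Gaussian noise.*
2. *Let $\mathcal S$ be the span of the eigenvectors of $\mathbf C_R$ with eigenvalue at least $\tau$. Let $\mathcal U$ be the span of $\mathcal E_R+\mathcal S$ over the field. Let $\mathbf X_0$ minimize $\|\mathbf y-\mathcal A(\mathbf X)\|$ over $\mathcal L(\mathcal U)$.*
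3. *For $j=0,1,\dots$, let $\mathbf u_j$ be a leading left singular vector of $\mathbf X_j$, unfolded along its first index. Let $\mathbf X_{j+1}$ minimize $\|\mathbf y-\mathcal A(\mathbf X)\|$ over the range of the derivative of $\phi$ at $\mathbf u_j$.*
4. *After $J$ steps, return the multiple $\hat{\mathbf x}$ of $\mathbf u_J$ that minimizes $\|\phi(\hat{\mathbf x})-\mathbf X_J\|$.*

**Theorem 3 (Stable recovery).** *Let Assumptions 2 hold. Estimator 2 runs in time polynomial in $M$, $N^d$ and $J$. With probability $1-O(N^{-c'})$,*

$$\|\phi(\hat{\mathbf x})-\phi(\mathbf x)\|\le2^{-J}+O(N^\alpha\|\mathbf n\|).$$

The proof is in Appendix D. Restricted isometry arguments need a restricted condition number close to one. Here it may be any fixed power of $N$.

### 3.3 Smoothed Measurement Systems

A small random perturbation makes every system satisfy the injectivity hypothesis. Let $N^{-\alpha}\le\varrho\le1$, and consider any of the following models:

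1. complex phase retrieval, $y_m=|\mathbf a_m^H\mathbf x|^2+n_m$, with $\mathbf a_m=\bar{\mathbf a}_m+\varrho\boldsymbol\xi_m$;
2. real power measurements, $y_m=(\mathbf a_m^T\mathbf x)^d+n_m$, with $\mathbf a_m=\bar{\mathbf a}_m+\varrho\boldsymbol\xi_m$;
3. general forms, $y_m=\langle\mathbf Q_m,\mathbf x^{\otimes d}\rangle+n_m$, with $\mathbf Q_m=\bar{\mathbf Q}_m+\varrho\boldsymbol\xi_m$.

The vectors $\bar{\mathbf a}_m$ and tensors $\bar{\mathbf Q}_m$ are arbitrary, of norm at most one. All real coordinates of the $\boldsymbol\xi_m$ are independent standard Gaussians, independent of $\mathbf g$.

**Corollary 2 (Smoothed recovery).** *There are constants $c'',C>0$, depending only on $\alpha$ and $d$, with the following property. Suppose that $M\ge N^{d-c''}$, $\|\mathbf n\|\le N^{-C}$, and $\mathbf x=\mathbf x_0+\mathbf g$ with $\|\mathbf x_0\|\le N^{1/2+c''}$. In each of the three models, with probability $1-O(N^{-c''})$, an algorithm running in time polynomial in $N^d$ and $J$ returns $\hat{\mathbf x}$ with*

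$$\|\phi(\hat{\mathbf x})-\phi(\mathbf x)\|\le2^{-J}+N^C\|\mathbf n\|.$$

The proof is in Appendix E.

## 4. Conclusions

For every polynomial measurement system, randomness of the signal alone permits a polynomial improvement over linearization. A sequence of linear spectral steps achieves it, provided that each step sees the data only through noise.

Two questions remain. First, our analysis loses a power of $K$ in each round, which is why $c$ depends on $\alpha$. It decreases like $1/\alpha$ for $d=2$ and exponentially for larger $d$. Can this dependence be removed?

Second, does every phase retrieval matrix admit a polynomial-time estimator with error $\sigma^2N^{1+o(1)}$ for Gaussian signals? This would need a cheaper form of deflation, since ours discards up to $N$ measurements for each direction found.

## Appendix A. Proof of Lemma 1

**Deflation.** Let $\boldsymbol\Pi$ project onto the orthogonal complement of $(\mathbf W^-)^{1/2}\mathcal N(\mathcal E)$, and put $\mathbf V=(\mathbf W^-)^{1/2}\boldsymbol\Pi$. Then $\mathbf V^T$ vanishes on $\mathcal N(\mathcal E)$. Moreover, $\mathbf V\mathbf V^T\preceq\mathbf W^-$ and $\operatorname{tr}(\mathbf W^--\mathbf V\mathbf V^T)\le w\dim\mathcal N(\mathcal E)$.

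**Capping.** For $\mathbf H\succ0$, write $\mathbf T=\mathbf T(\mathbf H,\mathbf C)$ and define

$$\mathbf S=\mathbf V^T\mathbf T\mathbf V,\qquad\mathbf W(\mathbf H)=\mathbf V(\mathbf I+\mathbf S)^{-1}\mathbf V^T.$$

The matrix $\mathbf W=\mathbf W(\mathbf H)$ satisfies (a) and is decreasing in $\mathbf H$. Since $(\mathbf I+\mathbf S)^{-1}\mathbf S(\mathbf I+\mathbf S)^{-1}\preceq(\mathbf I+\mathbf S)^{-1}$, we have $\mathbf W\mathbf T\mathbf W\preceq\mathbf W$. Hence

$$\mathbf W^{1/2}\mathbf T(\mathbf H,\mathbf C)\mathbf W^{1/2}\preceq\mathbf I.\tag{7}$$

Using $\|\mathbf V\|_{\rm op}^2\le w$, we also get

$$\operatorname{tr}(\mathbf V\mathbf V^T-\mathbf W)\le w\operatorname{tr}\big(\mathbf S(\mathbf I+\mathbf S)^{-1}\big)=w\operatorname{tr}(\mathbf W\mathbf T)=w\operatorname{tr}\big(\mathbf H\boldsymbol\Phi(\mathbf W,\mathbf C)\big).\tag{8}$$

**Iteration.** Set $\mathbf H_0=\mathbf C$ and

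$$\mathbf H_{j+1}=\big(\mathbf C^{-1}+\beta\boldsymbol\Phi(\mathbf W(\mathbf H_j),\mathbf C)\big)^{-1}.$$

This update is monotone and $\mathbf H_1\preceq\mathbf H_0$, so the sequence decreases. Stop at the first $j$ with $\mathbf H_j\preceq2\mathbf H_{j+1}$. Every earlier step at least halves the determinant. If $\|L\|_{\rm op}\le1$, then $\boldsymbol\Phi\preceq wN^{d-1}\mathbf I$, so $\mathbf H_j\succeq(1+\beta wN^{d-1})^{-1}\mathbf C$. This bounds the number of steps.

Return $\mathbf W=\mathbf W(\mathbf H_j)$ and $\mathbf C'=\mathbf H_{j+1}$. Then (b) holds by definition, and (c) follows from (7) and $\mathbf C'\preceq\mathbf H_j$. Finally, $\operatorname{tr}(\mathbf H_j\boldsymbol\Phi)\le2\operatorname{tr}(\mathbf C'\boldsymbol\Phi)\le2N/\beta$ by (b). Together with (8), this gives (d). ∎

## Appendix B. Proof of Theorem 1

We use two standard facts. The singular values of an $m\times n$ standard Gaussian matrix with $m\le n$ lie within $\sqrt m+u$ of $\sqrt n$, with probability at least $1-2e^{-u^2/2}$ (Davidson & Szarek, 2001). The unit sphere of $\mathbb R^N$ has an $\epsilon$-net of size at most $(1+2/\epsilon)^N$.

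We also need the following lemma, in which $\operatorname{div}$ acts on each row.

**Lemma 2 (Integration by parts).** *Let $\mathbf v\in\mathbb R^N$ have density proportional to $e^{-U}$ with $U$ smooth. Put $\boldsymbol\psi=\nabla U$ and $\mathbf H=\nabla^2U$. Let $\chi:\mathbb R^N\to[0,1]$ be 1-Lipschitz and compactly supported. Let $\mathbf Y:\mathbb R^N\to\mathbb R^{m\times N}$ be smooth, with $\|\mathbf Y\|\le b$ and $\|\nabla\mathbf Y\|\le b$ on the support of $\chi$. Then*

$$\mathbb E\big[\chi^2\|\mathbf Y\boldsymbol\psi-\operatorname{div}\mathbf Y\|^2\big]\le b^2\big(10+2\,\mathbb E[\chi^2\|\mathbf H\|_{\rm op}]\big).$$

*Proof.* For a smooth compactly supported vector field $\mathbf u$, put $\delta(\mathbf u)=\langle\boldsymbol\psi,\mathbf u\rangle-\operatorname{div}\mathbf u$. Then $\mathbb E[f\,\delta(\mathbf u)]=\mathbb E\langle\nabla f,\mathbf u\rangle$ and $\partial_i\delta(\mathbf u)=[\mathbf H\mathbf u]_i+\delta(\partial_i\mathbf u)$. Applying the first identity twice gives

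$$\mathbb E\,\delta(\mathbf u)^2=\mathbb E\Big[\mathbf u^T\mathbf H\mathbf u+\sum_{i,j}\partial_iu_j\,\partial_ju_i\Big]\le\mathbb E\big[\|\mathbf H\|_{\rm op}\|\mathbf u\|^2+\|\nabla\mathbf u\|^2\big].$$

By mollification, this extends to compactly supported Lipschitz fields. Apply it to the rows of $\chi\mathbf Y$ and sum:

$$\mathbb E\|\chi(\mathbf Y\boldsymbol\psi-\operatorname{div}\mathbf Y)-\mathbf Y\nabla\chi\|^2\le b^2\big(\mathbb E[\chi^2\|\mathbf H\|_{\rm op}]+4\big).$$

The claim follows because $\|\mathbf Y\nabla\chi\|\le b$. ∎

**Dimensions and running time.** Clearly $\dim\mathcal E_t\le tk$. There are at most $2N^{d-1}$ monomials of degree less than $d$, so $\operatorname{tr}(\mathbf I-\mathbf W_0/w_0)\le2N^{d-1}$. By Lemma 1(d), each round increases $\operatorname{tr}(\mathbf I-\mathbf W_t/w_t)$ by at most $(R+2)N^{d-c}$. Therefore

$$\dim\mathcal P\le2\operatorname{tr}(\mathbf I-\mathbf W_R/w_R)\lesssim N^{d-c}.$$

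The running time is polynomial by Lemma 1, since $w_t\le N^{2\alpha+1}$.

**Deterministic bounds.** The matrices $\mathbf C_t$ decrease, so the norms $|\cdot|_t$ increase. Lemma 1(c) says that, for every tensor $\mathbf X$ and $t\ge1$,

$$\|L(\mathbf X)\|_{\mathbf W_t}\le\big\|\big(\mathbf C_t^{-1/2}\otimes(\mathbf C_{t-1}^{-1/2})^{\otimes(d-1)}\big)\mathbf X\big\|.\tag{9}$$

Since $\mathbf W_t\preceq\gamma\mathbf W_{t-1}$, we also have

$$\|B(\mathbf v_1,\dots,\mathbf v_d)\|_{\mathbf W_t}^2\le\gamma\prod_{j=1}^d|\mathbf v_j|_{t-1}^2.\tag{10}$$

For $t\ge2$ this follows from (9) at round $t-1$. For $t=1$ it follows from $w_0\le1$ and $\|L\|_{\rm op}\le1$.

The matrix $\mathbf W_t$ vanishes on $\mathcal N(\mathcal E_{t-1})$ and on the coefficients of $F_{\rm low}$. Thus, whenever $\mathbf x-\mathbf h\in\mathcal E_{t-1}$,

$$\mathbf W_tF(\mathbf x+\mathbf u)=\mathbf W_tB(\mathbf h+\mathbf u,\dots,\mathbf h+\mathbf u)\qquad\text{for all }\mathbf u.\tag{11}$$

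**The sketch events.** Let $\mathcal F_t$ be the $\sigma$-field generated by $(\boldsymbol\Omega_s,\mathbf Z_s)_{s\le t}$. Then $\mathcal E_{t-1}$, $\mathbf W_t$ and $\mathbf C_t$ are $\mathcal F_{t-1}$-measurable. Let $\mathcal K_t\in\mathcal F_t$ be the event that, for all $\mathbf v_1,\dots,\mathbf v_d$,

$$\|\mathbf D_t(B(\mathbf v_1,\dots,\mathbf v_d))\boldsymbol\Omega_t\|\le C_d\,|\mathbf v_1|_t\prod_{j\ge2}|\mathbf v_j|_{t-1}.\tag{12}$$

By (5) and (9), this inequality holds with constant one if $\boldsymbol\Omega_t$ is omitted. For a fixed matrix $\mathbf Y$ with $\|\mathbf Y\|\le1$, Gaussian concentration gives

$$\mathbb P(\|\mathbf Y\boldsymbol\Omega_t\|>1+u)\le e^{-9Nu^2/2}.$$

Take a union bound over $1/(2d)$-nets in the $d$ arguments and use multilinearity. For a large enough constant $C_d$, we obtain $\mathbb P(\mathcal K_t)\ge1-e^{-N}$.

**The induction.** Let $\mathcal G_t$ be the event that (6) holds up to index $t$ and that $\mathcal K_1,\dots,\mathcal K_t$ occur. Since $\|\mathbf x\|\le(K+2)\sqrt N$ with probability at least $1-e^{-N/2}$, the event $\mathcal G_0$ has at least this probability. Put $\ell=K^{1/(2d)}$. It suffices to prove that

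$$\mathbb P(\mathcal G_{t-1}\setminus\mathcal G_t)\lesssim\ell^{-2}\qquad(1\le t\le R).$$

Fix $t$, and write $\Lambda=\Lambda_{t-1}$ and $\zeta=\zeta_t$. Conditionally on $\mathcal F_{t-1}$, use the coordinates $\mathbf v=\mathbf C_{t-1}^{-1/2}\mathbf x$, in which $|\cdot|_{t-1}$ is Euclidean. Define

$$\rho(\mathbf x)=\max_{0\le s<t}\frac{\operatorname{dist}_s(\mathbf x,\mathcal E_s)}{\sqrt{\Lambda_sN}},\qquad\chi=\mathbf 1_{\mathcal K_1\cap\dots\cap\mathcal K_{t-1}}\cdot\min\{1,(2-\rho)_+\}.$$

As a function of $\mathbf v$, the cutoff $\chi$ is 1-Lipschitz. It is compactly supported because $\mathcal E_0=\{\mathbf 0\}$. It equals one on $\mathcal G_{t-1}$.

**Step 1: the posterior is smooth.** Put $\mathbf G_s(\mathbf x)=\zeta_s^{-1}\mathbf D_s(F(\mathbf x))\boldsymbol\Omega_s$. By (4), the noise $\boldsymbol\Xi_s$ is standard Gaussian given $(\mathbf x,\mathcal F_{s-1},\boldsymbol\Omega_s)$. By Bayes' rule, the conditional density of $\mathbf x$ given $\mathcal F_{t-1}$ is proportional to $e^{-U}$, where

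$$U(\mathbf x)=\tfrac12\|\mathbf x-\mathbf x_0\|^2+\tfrac12\sum_{1\le s<t}\|\mathbf Z_s-\mathbf G_s(\mathbf x)\|^2.$$

At the true signal, the Hessian is

$$\nabla^2U[\mathbf u,\mathbf u]=\|\mathbf u\|^2+\sum_{1\le s<t}\Big(\|\nabla\mathbf G_s[\mathbf u]\|^2-\langle\boldsymbol\Xi_s,\nabla^2\mathbf G_s[\mathbf u,\mathbf u]\rangle\Big).$$

Let $\mathcal B_s$ be the event that $\mathcal K_s$ occurs and $\operatorname{dist}_{s-1}(\mathbf x,\mathcal E_{s-1})^2\le4\Lambda_{s-1}N$. On $\mathcal B_s$, (11), (12) and the definition of $\zeta_s$ give

$$\|\nabla\mathbf G_s[\mathbf u]\|\lesssim|\mathbf u|_s,\qquad\|\nabla^2\mathbf G_s[\mathbf u,\mathbf u']\|\lesssim N^{-1/2}|\mathbf u|_s|\mathbf u'|_s.$$

Both $\mathcal B_s$ and $\nabla^2\mathbf G_s(\mathbf x)$ are determined by $(\mathbf x,\mathcal F_{s-1},\boldsymbol\Omega_s)$. Conditionally on these, and on $\mathcal B_s$, the form $\langle\boldsymbol\Xi_s,\nabla^2\mathbf G_s[\mathbf u,\mathbf u']\rangle$ is centered Gaussian with variance $O(1/N)$ for $|\mathbf u|_s=|\mathbf u'|_s=1$. Its supremum over such pairs is at most twice its maximum over a pair of $1/4$-nets. The supremum therefore has conditional expectation $O(1)$.

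Now $\chi^2\le\mathbf 1_{\mathcal B_s}$ and $|\cdot|_s\le|\cdot|_{t-1}$ for $s<t$. Let $\boldsymbol\psi$ and $\mathbf H$ be the gradient and Hessian of $U$ in the coordinates $\mathbf v$. We have shown that

$$\mathbb E[\chi^2\|\mathbf H\|_{\rm op}]\lesssim1.\tag{13}$$

**Step 2: integration by parts.** Let $\mathbf c_j$ and $\mathbf c'_i$ be the columns of $\mathbf C_{t-1}^{1/2}$ and $\mathbf C_t^{1/2}$. View $\mathbf D_t(F(\mathbf x))$ as the tensor field

$$\mathbf Y_0[i,j_2,\dots,j_d]=\big\langle F(\mathbf x),\mathbf W_tB(\mathbf c'_i,\mathbf c_{j_2},\dots,\mathbf c_{j_d})\big\rangle.$$

For $1\le m\le d-1$, let $\mathbf Y_m$ be the divergence of $\mathbf Y_{m-1}$ in its last index, taken with respect to $\mathbf v$. Differentiating in $v_j$ means differentiating along $\mathbf c_j$. So the last of these fields is the vector

$$\mathbf Y_{d-1}=d!\,\mathbf C_t^{1/2}\boldsymbol\Phi_t\mathbf x,\qquad\boldsymbol\Phi_t=\boldsymbol\Phi(\mathbf W_t,\mathbf C_{t-1}).\tag{14}$$

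Put $b^2=\gamma(\Lambda N)^d$. By (3),

$$b=\zeta\sqrt{\gamma\Lambda N}\le\zeta\sqrt{kN}\le\zeta N.\tag{15}$$

On the support of $\chi$, equations (5), (10) and (11) give, for $0\le m\le d$,

$$\|\nabla^m\mathbf Y_0\|^2\le(d!)^2\,\gamma\,(4\Lambda N)^{d-m}N^m\lesssim b^2.$$

Each entry of $\mathbf Y_m$ is a sum of $N^m$ entries of $\nabla^m\mathbf Y_0$, and different entries of $\mathbf Y_m$ use disjoint sets of them. The same holds for $\nabla\mathbf Y_m$ and $\nabla^{m+1}\mathbf Y_0$. By the Cauchy–Schwarz inequality, $\|\mathbf Y_m\|+\|\nabla\mathbf Y_m\|\lesssim N^{m/2}b$.

Apply Lemma 2, conditionally on $\mathcal F_{t-1}$, to each of $\mathbf Y_0,\dots,\mathbf Y_{d-2}$ and to the constant field $\mathbf I_N$. With (13), and with $\boldsymbol\varepsilon_m=\mathbf Y_{m-1}\boldsymbol\psi-\mathbf Y_m$, this yields

$$\mathbb E[\chi^2\|\boldsymbol\varepsilon_m\|^2]\lesssim N^{m-1}b^2,\qquad\mathbb E[\chi^2\|\boldsymbol\psi\|^2]\lesssim N.$$

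By Markov's inequality, on $\mathcal G_{t-1}$ and outside an event of probability $O(\ell^{-2})$,

$$\|\boldsymbol\psi\|\le\ell\sqrt N,\qquad\|\boldsymbol\varepsilon_m\|\le\ell N^{(m-1)/2}b\quad(1\le m\le d-1).$$

Contracting the trailing indices with $\boldsymbol\psi$ gives the telescoping identity

$$\mathbf Y_0\boldsymbol\psi^{\otimes(d-1)}-\mathbf Y_{d-1}=\sum_{m=1}^{d-1}\boldsymbol\varepsilon_m\boldsymbol\psi^{\otimes(d-1-m)}.$$

Using (15), we conclude that

$$\|\mathbf Y_0\boldsymbol\psi^{\otimes(d-1)}-\mathbf Y_{d-1}\|\le d\,\ell^{d-1}bN^{(d-2)/2}\le d\,\ell^{d-1}\zeta N^{d/2}.\tag{16}$$

**Step 3: the spectral step.** Unfold $\mathbf Y_0$ as an $N\times N^{d-1}$ matrix. It is independent of the Gaussian draw of $\boldsymbol\Omega_t$, and its row space has dimension at most $N$. Outside an event of probability $O(e^{-N/8})$, the following all hold:

- $\boldsymbol\Omega_t$ is not replaced by zero;
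- $\frac12\|\mathbf r\|\le\|\mathbf r\boldsymbol\Omega_t\|\le2\|\mathbf r\|$ for every $\mathbf r$ in the row space of $\mathbf Y_0$;
- $\|\boldsymbol\Xi_t\|_{\rm op}\le5\sqrt N$.

On $\mathcal G_{t-1}$ we have $\|\mathbf Y_0\|\le b$ by (5), (10) and (11). Hence $\|\mathbf G_t(\mathbf x)\|\le2\sqrt{kN}$ by (15). The $(k+1)$th singular value of $\mathbf G_t(\mathbf x)$ is then at most $2\sqrt N$, and that of $\mathbf Z_t$ is at most $7\sqrt N$.

Let $\mathbf P^\perp$ project onto $\mathcal U_t^\perp$. It follows that $\|\mathbf P^\perp\mathbf G_t(\mathbf x)\|_{\rm op}\le12\sqrt N$, and therefore $\|\mathbf P^\perp\mathbf Y_0\|_{\rm op}\le24\zeta\sqrt N$. Combining this with (16) and $\|\boldsymbol\psi\|\le\ell\sqrt N$ gives

$$\|\mathbf P^\perp\mathbf Y_{d-1}\|\lesssim\ell^{d-1}\zeta N^{d/2}.$$

By (14), the vector $\mathbf q=\beta\mathbf C_t^{1/2}\boldsymbol\Phi_t\mathbf x$ satisfies

$$\|\mathbf P^\perp\mathbf q\|\lesssim\ell^{d-1}\beta\zeta N^{d/2}=\ell^{d-1}K\Lambda^{(d-1)/2}\sqrt N.\tag{17}$$

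**Step 4: the new distance.** Write $\mathbf x=\mathbf p+\mathbf h$ with $\mathbf p\in\mathcal E_{t-1}$ and $|\mathbf h|_{t-1}^2\le\Lambda N$. Since $\mathbf W_t$ vanishes on $\mathcal N(\mathcal E_{t-1})$, we have $\boldsymbol\Phi_t\mathbf p=\mathbf 0$. Lemma 1(b) then gives

$$\mathbf x=\mathbf p+\mathbf C_t(\mathbf C_{t-1}^{-1}+\beta\boldsymbol\Phi_t)\mathbf h=\mathbf p+\mathbf C_t\mathbf C_{t-1}^{-1}\mathbf h+\mathbf C_t^{1/2}\mathbf q.$$

The vector $\mathbf p+\mathbf C_t^{1/2}(\mathbf I-\mathbf P^\perp)\mathbf q$ belongs to $\mathcal E_t$. Also, $|\mathbf C_t\mathbf C_{t-1}^{-1}\mathbf h|_t\le|\mathbf h|_{t-1}$ because $\mathbf C_t\preceq\mathbf C_{t-1}$. By (17) and $\ell^{d-1}=K^{1/2-1/(2d)}$,

$$\operatorname{dist}_t(\mathbf x,\mathcal E_t)\le\sqrt{\Lambda N}+\|\mathbf P^\perp\mathbf q\|\le K^{3/2}\Lambda^{(d-1)/2}\sqrt N=\sqrt{\Lambda_tN}$$

for large $N$. The excluded events, together with the complement of $\mathcal K_t$, have probability $O(\ell^{-2})=O(N^{-c/d})$. ∎

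## Appendix C. Proof of Theorem 2

Let $\mathcal V=\mathcal P+\mathcal N(\mathcal E_R)$. By Theorem 1, $\dim\mathcal V\lesssim N^{d-c}$. On the event (6), write $\mathbf x=\mathbf p+\mathbf h$ with $\mathbf p\in\mathcal E_R$ and $|\mathbf h|_R^2\le\Lambda_RN$.

The coefficients of $F_{\rm low}$ lie in $\ker\mathbf W_R\subseteq\mathcal P$, so $F(\mathbf x)-L(\mathbf h^{\otimes d})\in\mathcal V$. By the definition of $\mathcal P$, followed by (9) and (3),

$$\operatorname{dist}(F(\mathbf x),\mathcal V)^2\le\frac2{w_R}\|L(\mathbf h^{\otimes d})\|_{\mathbf W_R}^2\le\frac{8\bar\sigma^2}N(\Lambda_RN)^d\le8\bar\sigma^2N^{d-c}.$$

The noise $\mathbf e^{(R+1)}$ is independent of $(\mathbf x,\mathcal V)$. Given these, the squared norm of its projection onto $\mathcal V$ is chi-squared with $O(N^{d-c})$ degrees of freedom. It is therefore $O(N^{d-c})$ outside an event of probability $e^{-N}$. Adding the two contributions proves the claim. ∎

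## Appendix D. Proof of Theorem 3

In this appendix, $c$ and $R$ correspond to the exponent $\alpha'$.

**Reduction to Theorem 1.** Let $\iota$ be the linear map on real symmetric tensors with $\iota(\mathbf u^{\otimes d})=\phi(\mathbf u)$. It is the identity in the real case and $\mathbf X\mapsto\mathbf J\mathbf X\mathbf J^H$ in the complex case. Thus $L=\frac12\mathcal A\circ\iota$ has norm at most one.

Given $\mathbf x$ and $\mathbf n$, the input of Estimator 1 is within total variation distance $\|\mathbf n\|/\sigma\le1/N$ of the model (1). So (6) holds with probability $1-O(N^{-c'})$. It implies $\|\mathbf x\|\le N$. Outside an event of exponentially small probability, we also have $\|\mathbf x\|\ge1$.

**The subspace is small.** Put $r_0=\lceil N^{1-c/(2d)}\rceil$, and suppose that $\dim\mathcal S\ge2r_0$. Then $\mathcal S$ contains $r_0$ vectors that are orthonormal over the field. In the complex case, choose them one at a time; each choice imposes two real linear conditions on later choices.

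The symmetric tensors over the real span of these vectors form a space on which $\iota$ is an isometry. Its dimension is at least $r_0^d/d!\ge N^{d-c/2}/d!$, which exceeds $\dim\mathcal P$. Hence it contains a unit tensor $\mathbf X$ with $L(\mathbf X)\perp\mathcal P$. By injectivity, (9), and the definition of $\mathcal S$,

$$\tfrac14N^{-2\alpha}\le\|L(\mathbf X)\|^2\le\frac2{w_R}\|L(\mathbf X)\|_{\mathbf W_R}^2\le\frac{2\tau^{-d}}{w_R}=8(R+1)N^{-2\alpha-1}.$$

This is false for large $N$. Therefore $\dim\mathcal U\le RN^{1-c}+2r_0\le N^{1-c'}$.

**The first fit.** Write $\mathbf x=\mathbf p+\mathbf h$ as in Appendix C. The component of $\mathbf h$ orthogonal to $\mathcal S$ has squared norm at most $\tau|\mathbf h|_R^2\le\tau N^2$. So $\operatorname{dist}(\mathbf x,\mathcal U)\le N^{-2\alpha-d}$, and

$$\operatorname{dist}(\phi(\mathbf x),\mathcal L(\mathcal U))\le d\|\mathbf x\|^{d-1}N^{-2\alpha-d}\le dN^{-2\alpha-1}.$$

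Let $\mathcal T$ be any linear space on which $\|\mathcal A(\mathbf X)\|\ge N^{-\alpha}\|\mathbf X\|$. Let $\mathbf X^+$ be the least-squares solution over $\mathcal T$, and let $\mathbf X^\star$ be the projection of $\phi(\mathbf x)$ onto $\mathcal T$. Then $\|\mathcal A(\mathbf X^+-\mathbf X^\star)\|\le\|\mathbf y-\mathcal A(\mathbf X^\star)\|$, which gives

$$\|\mathbf X^+-\phi(\mathbf x)\|\le2N^\alpha\operatorname{dist}(\phi(\mathbf x),\mathcal T)+N^\alpha\|\mathbf n\|.\tag{18}$$

Put $\epsilon_j=\|\mathbf X_j-\phi(\mathbf x)\|$. Since $N^\alpha\|\mathbf n\|\le N^{-\alpha-1}$, we obtain $\epsilon_0\le(2d+1)N^{-\alpha-1}$.

**Refinement.** Write $\mathbf x=\lambda\mathbf u_j+\mathbf x_\perp$ with $\mathbf x_\perp\perp\mathbf u_j$. The unfolding of $\phi(\mathbf x)$ has rank one, so the second singular value of $\mathbf X_j$ is at most $\epsilon_j$. Projecting both unfoldings onto $\mathbf u_j^\perp$ shows that

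$$\|\mathbf x_\perp\|\,\|\mathbf x\|^{d-1}\le2\epsilon_j.\tag{19}$$

Let $\mathcal T_j$ be the range of the derivative of $\phi$ at $\mathbf u_j$. Each of its elements belongs to $\mathcal L(\mathcal U')$ for some $\mathcal U'$ of dimension at most two, so (18) applies to $\mathcal T_j$. In the expansion of $\phi(\lambda\mathbf u_j+\mathbf x_\perp)$, the terms of order zero and one in $\mathbf x_\perp$ belong to $\mathcal T_j$. By (19) and $\|\mathbf x\|\ge1$,

$$\operatorname{dist}(\phi(\mathbf x),\mathcal T_j)\le2^d\|\mathbf x\|^{d-2}\|\mathbf x_\perp\|^2\le2^{d+2}\epsilon_j^2.$$

By (18) and induction, for large $N$ we have $\epsilon_j\le(2d+1)N^{-\alpha-1}$ and $\epsilon_{j+1}\le\epsilon_j/2+N^\alpha\|\mathbf n\|$. Thus

$$\epsilon_J\le2^{-J}\epsilon_0+2N^\alpha\|\mathbf n\|.$$

Finally, (19) gives $\|\phi(\lambda\mathbf u_J)-\phi(\mathbf x)\|\le2d\,\epsilon_J$. The choice of $\hat{\mathbf x}$ then yields $\|\phi(\hat{\mathbf x})-\phi(\mathbf x)\|\le(2d+2)\epsilon_J$. ∎

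## Appendix E. Proof of Corollary 2

Put $\alpha_1=d(\alpha+1)$. Let $c'$ be the constant of Theorem 3 for the exponent $\alpha_1$, and set $c''=c'/2$ and $r=\lfloor N^{1-c'}\rfloor$. Keep only $M=\lceil N^{d-c''}\rceil$ measurements. Write them as $y_m=q_m(\phi(\mathbf x))+n_m$ with $q_m$ linear, and define

$$\mathcal A=M^{-1/2}(3\sqrt N)^{-d}\,(q_m)_{m\le M}.$$

With probability at least $1-Me^{-N/2}$, every $q_m$ has norm at most $(3\sqrt N)^d$. Then $\|\mathcal A\|_{\rm op}\le1$.

**A fixed tensor.** Fix a unit symmetric tensor, or a unit Hermitian matrix, $\mathbf X$. Then $q_m(\mathbf X)$ is a polynomial of degree at most $d$ in $\boldsymbol\xi_m$. Its top Hermite component does not depend on $\bar{\mathbf a}_m$ or $\bar{\mathbf Q}_m$. In the three models, that component has second moment $4\varrho^4$, $d!\,\varrho^{2d}$ and $\varrho^2$, respectively. Hence $\mathbb E\,q_m(\mathbf X)^2\ge\varrho^{2d}$.

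A polynomial $q$ of degree at most $d$ in Gaussian variables satisfies $\mathbb E\,q^4\le9^d(\mathbb E\,q^2)^2$ (Janson, 1997). By the Paley–Zygmund inequality, $q_m(\mathbf X)^2\ge\varrho^{2d}/2$ with probability at least $p=9^{-d}/4$. By the Chernoff bound, this happens for at least $pM/2$ indices, outside an event of probability $e^{-pM/8}$. In that case,

$$\|\mathcal A(\mathbf X)\|\ge\tfrac12\sqrt p\,\varrho^d(3\sqrt N)^{-d}\ge2N^{-\alpha_1}$$

for large $N$.

**All low-rank tensors.** A unit element of $\mathcal L(\mathcal U)$ with $\dim\mathcal U\le r$ is described by $r$ orthonormal vectors and a unit core tensor. These elements therefore have an $N^{-\alpha_1}$-net whose size has logarithm

$$O\big((Nr+r^d)\log N\big)=O(N^{d-c'}\log N)=o(M).$$

A union bound over the net, together with $\|\mathcal A\|_{\rm op}\le1$, shows that $\mathcal A$ is $(N^{1-c'},N^{-\alpha_1})$-injective with probability $1-O(Me^{-N/2})$. Condition on $\mathcal A$ and apply Theorem 3 to the rescaled data. The rescaling only decreases the noise. ∎
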